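\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}

\title[Two upper bounds for triangle Ramsey numbers]{$R(K_3,K_{11}-P_3)\leq 41$ and $R(3,k)\leq k^2/(\log k+\frac1{20}\log\log k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen $R(3,10)\leq 41$ to $R(K_3,K_{11}-P_3)\leq 41$. For all large $k$ we improve the upper bound on $R(3,k)$ from $k^2/(\log k+O(1))$ to $k^2/(\log k+\frac1{20}\log\log k)$. We do not decide whether $R(3,10)$ is $40$ or $41$.
\end{abstract}

\maketitle

\section{Introduction}
For a graph $H$, let $R(K_3,H)$ be the least $n$ such that the complement of every triangle-free graph on $n$ vertices contains $H$, and write $R(3,k)=R(K_3,K_k)$. The known small values are collected in \cite{Ra}. Exoo \cite{Ex} proved that $R(3,10)\geq 40$, and Angeltveit \cite{An} proved by a large computation that $R(3,10)\leq 41$. We have not been able to close this gap. We prove instead that $41$ vertices force a larger configuration, and we give a new upper bound on $R(3,k)$ for every large $k$.

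\begin{theorem}\label{t:small}
Every triangle-free graph on $41$ vertices has an independent set of size $10$ and an eleventh vertex with at most two neighbours in that set. Equivalently, $R(K_3,K_{11}-P_3)\leq 41$, where $P_3$ is the path with two edges.
\end{theorem}

This contains $R(3,10)\leq 41$, from which it is a short deduction. We cannot replace ``two'' by ``one'', because $R(K_3,K_{11}-e)\geq 42$ by \cite{MPR}. Most of the paper is spent on the second result, which uses no computation. All logarithms are natural.

\begin{theorem}\label{t:main}
If $d$ is sufficiently large, then every triangle-free graph $G$ with $n$ vertices and average degree $d$ satisfies
\[
 \alpha(G)\geq \frac nd\Bigl(\log d+\frac1{20}\log\log d\Bigr).
\]
Moreover, for all sufficiently large $k$,
\[
 R(3,k)\leq \frac{k^2}{\log k+\frac1{20}\log\log k}.
\]
\end{theorem}

Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that $R(3,k)=O(k^2/\log k)$. In 1983 Shearer \cite{Sh83} proved that $\alpha(G)\geq \frac nd(\log d-1)$, which gives $R(3,k)\leq k^2/(\log k+O(1))$. Later refinements, such as \cite{Sh91,MS}, still give $\frac nd(\log d+O(1))$ for regular graphs. As far as we know, Theorem \ref{t:main} is the first bound in which the term added to $\log d$ tends to infinity. The best lower bound is $R(3,k)\geq(\frac12+o(1))k^2/\log k$ \cite{HHKP}. See \cite{Mo} for a recent survey.

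\subsection{Sources of the ideas}
The count in Section \ref{s:small} is the borderline case of \cite[Lemma 2.1]{BGS}. Our use of the hard-core model starts from Davies, Jenssen, Perkins and Roberts \cite{DJPR}, who also proposed integrating a lower bound on the variance. Bounds of that kind are proved in \cite{DST,ZX}, and we claim no novelty for Lemma \ref{l:size}. Greedy processes with martingale weights go back to Johansson \cite{Jo}; ours is modelled on that of Martinsson \cite{Ma}, with a concentration argument as in Freedman \cite{Fr}. Trading one vertex of an independent set for two is a standard move in local search \cite{ARW}.

\section{Outline of proof}
We use two published results on triangle-free graphs $G$ with $n$ vertices.

First, Shearer \cite{Sh83} proved that if $G$ has average degree $z$ then $\alpha(G)\geq nf(z)$, where $f(z)=(z\log z-z+1)/(z-1)^2$ is convex and decreasing on $[0,\infty)$. By Jensen's inequality, a random triangle-free graph $\cC$ with expected order at least $a$ and expected degree sum at most $b$ therefore satisfies
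\begin{equation}\label{e:shearer}
 \E\,\alpha(\cC)\geq a\,f(b/a).
\end{equation}

Second, the \emph{hard-core model} with parameter $\lambda>0$ chooses an independent set $I$ with probability proportional to $\lambda^{|I|}$. By \cite[Theorem 3]{DJPR}, if $G$ has maximum degree at most $d$ then
\begin{equation}\label{e:djpr}
 \E|I|\geq \frac nd\cdot\frac{\lambda}{(1+\lambda)\log(1+\lambda)}\,L\bigl(d\log(1+\lambda)\bigr).
\end{equation}
Here $L$ is the inverse of $z\mapsto ze^z$, and $L(z)\geq\log z-\log\log z$ for $z\geq e$.

\begin{prop}\label{p:max}
If $d$ is a sufficiently large real number, then every triangle-free graph $G$ with $n$ vertices and maximum degree at most $d$ satisfies
\[
 \alpha(G)\geq\frac nd\,(\log d+0.052\log\log d).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main} from Proposition \ref{p:max}]
A triangle-free graph with $\alpha(G)\leq k-1$ has maximum degree less than $k$. So the proposition with $d=k$ gives the bound on $R(3,k)$.

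Now let $G$ have average degree $d$ and put $x=\log d$. As long as the current graph, with $n'$ vertices, has average degree $z>\sqrt d$ and a vertex of degree greater than $(1+3/x)z$, delete such a vertex. Each step lowers $z$ by at most $2$. With $r=2(1+3/x)$, it multiplies $n'z$ by at most $1-r/n'\leq(1-1/n')^r$. Since $r(1-2/x)\geq 2-2/x$, the quantity
\[
 n'z^{-1+2/x}=(n')^{2-2/x}(n'z)^{-(1-2/x)}
\]
does not decrease. When we stop, write $z=de^{-s}$. Then $n'/z\geq e^{2s/x}n/d$.

If $z\leq\sqrt d$, then $z\geq \sqrt d-2$ and $s\geq x/2$, so Shearer's bound gives $\alpha(G)\geq e\,(x/2-O(1))n/d$, which is more than enough. Otherwise $s<x/2$ and the maximum degree is at most $(1+3/x)z$. The proposition then gives
\[
 \alpha(G)\geq \frac nd\,e^{2s/x}\bigl(x-s+0.052\log x-O(1)\bigr),
\]
and $e^{2s/x}(x-s)\geq(1+2s/x)(x-s)\geq x$.
\end{proof}

Proposition \ref{p:max} is proved in three stages. With $x=\log d$, and with sizes measured in units of $n/d$, they are as follows.
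\begin{enumerate}
 \item Sample $I$ from the hard-core model. This gives nearly $x-\log x$.
 \item Extend $I$ by a random greedy process. This gives nearly $\log x$ more, and brings us close to Shearer's bound.
 \item Replace some vertices of $I$ by two of their neighbours. There are polynomially many such exchanges in terms of $x$, and their conflicts form few triangles. Applying \eqref{e:shearer} to the conflicts gains a further multiple of $\log x$.
\end{enumerate}
The main difficulty is that $G$ may have very large codegrees. Lemma \ref{l:pairs} shows that large codegrees are nevertheless rare in the graph left after the first stage. Before starting, we dispose of Theorem \ref{t:small}.

\section{The special case of $41$ vertices}\label{s:small}

\begin{proof}[Proof of Theorem \ref{t:small}]
Let $G$ be a counterexample. It has no independent set of size $11$, so all degrees are at most $10$. By \cite[Theorem 1]{An}, which says that $R(3,10)\leq 41$, it has an independent set of size $10$. At least $3\cdot 31=93$ edges leave this set, so some vertex has degree $10$.

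Let $v$ be any vertex of degree $10$. Then $N(v)$ is an independent set of size $10$, so each of the $30$ non-neighbours of $v$ has at least three neighbours in $N(v)$. There are at most $10\cdot 9=90$ such edges. Hence every neighbour of $v$ has degree $10$, and every non-neighbour of $v$ has exactly three neighbours in $N(v)$.

It follows that $G$ is connected and $10$-regular, and that its adjacency matrix $B$ satisfies $B^2+3B-7=0$ on the orthogonal complement of the constant vector. The $40$ eigenvalues there are $(-3\pm\sqrt{37})/2$. As the trace of $B$ is rational, each occurs $20$ times. The trace is then $10-60$, whereas it must be $0$.
\end{proof}

\section{The hard-core model}
From now on $G$ and $d$ are as in Proposition \ref{p:max}, and $x=\log d$. Asymptotic notation refers to $d\to\infty$ and is uniform in $G$.

Let $I$ be drawn from the hard-core model. Let $U=U(I)$ be the set of vertices outside $I$ with no neighbour in $I$, and put $Y_v=|N(v)\cap U|$. Define
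\[
 m=\E|U|,\qquad D_0=\frac1m\,\E\sum_{v\in U}Y_v.
\]
For $u\in I$, the \emph{block} $P_u$ is the set of vertices whose only neighbour in $I$ is $u$. Vertices that lie in a block are called \emph{singles}. Note that $P_u=N(u)\cap U(I\setminus\{u\})$, and that blocks are pairwise disjoint independent sets.

\subsection{Two basic facts}
Adding $k$ vertices to an independent set multiplies its probability by $\lambda^k$. So for any function $h$,
\begin{equation}\label{e:switch}
 \E\sum h\bigl(u_1,\dots,u_k;I\setminus\{u_1,\dots,u_k\}\bigr)=\lambda^k\,\E\sum h(u_1,\dots,u_k;I).
\end{equation}
The first sum is over $k$-tuples of distinct vertices of $I$, and the second is over $k$-tuples of distinct, pairwise non-adjacent vertices of $U$. In particular $\E|I|=\lambda m$, and the expected number of singles is $\lambda mD_0$.

Next, fix a vertex $v$. If $v\in U(I)$ and $T\subseteq N(v)\cap U(I)$, then $I\cup T$ is independent because $G$ is triangle-free, and it determines both $I$ and $T$. Summing probabilities gives
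\begin{equation}\label{e:tail}
 \E\bigl[\mathbf 1_{v\in U}(1+\lambda)^{Y_v}\bigr]\leq 1.
\end{equation}

\subsection{The size of $I$}

\begin{lemma}\label{l:size}
For $1/x\leq\lambda\leq 1$ we have $D_0\leq x/\log(1+\lambda)$ and
\[
 \E|I|\geq \frac nd\bigl(x-\log x+\log\lambda-O(1)\bigr).
\]
\end{lemma}

\begin{proof}
Put $y(\lambda)=(d/n)\E|I|$. Its derivative with respect to $\log\lambda$ is $(d/n)\operatorname{Var}|I|$, so $y$ is increasing. By \eqref{e:djpr}, $y(\lambda)\geq y(1/x)\geq x-2\log x-O(1)$. Summing \eqref{e:tail} over $v$ and using Jensen's inequality gives
\[
 (1+\lambda)^{D_0}\leq n/m=\lambda d/y\leq d.
\]
This proves the first claim, and shows that $\lambda D_0\leq(1+\lambda)x$.

Let $g=|I|-\lambda|U|$. By \eqref{e:switch}, every function $h$ satisfies
\[
 \E[g\,h(I)]=\lambda\,\E\sum_{u\in U}\bigl(h(I\cup\{u\})-h(I)\bigr).
\]
Taking $h=1$, $h=|I|$ and $h=g$ in turn gives $\E g=0$, $\E[g|I|]=\lambda m$ and $\E g^2=\lambda m(1+\lambda+\lambda D_0)$. By Cauchy--Schwarz, $\operatorname{Var}|I|\geq \lambda m/(1+\lambda+\lambda D_0)$. Hence
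\[
 \frac{\mathrm dy}{\mathrm d\log\lambda}\geq\frac{y}{(1+\lambda)(x+1)}\geq 1-\lambda-O\Bigl(\frac{\log x}x\Bigr).
\]
Integrating from $\lambda=1/x$ finishes the proof.
\end{proof}

For the rest of the paper we fix
\[
 \delta=\frac1{1000},\qquad \lambda=x^{-\delta},\qquad D=\frac{x+\sqrt x}{\log(1+\lambda)}=(1+o(1))x^{1+\delta}.
\]
Lemma \ref{l:size} gives $D_0\leq D$ and
\begin{equation}\label{e:sizes}
 \E|I|\geq\frac nd\bigl(x-(1+\delta)\log x-O(1)\bigr),\qquad \frac mD\geq(1-o(1))\frac nd.
\end{equation}

\subsection{Degrees and codegrees in $G[U]$}
For $0\leq j\leq x$, the function $y^j(1+\lambda)^{-y}$ is decreasing for $y\geq D$. So \eqref{e:tail} gives
\begin{equation}\label{e:high}
 \E\sum_{v\in U,\ Y_v\geq y}Y_v^j\leq n\,y^j(1+\lambda)^{-y}\qquad(y\geq D).
\end{equation}
Call a quantity \emph{negligible} if it is $O(me^{-\sqrt x/2})$. For fixed $j$, the expected number of walks of length $j$ in $G[U]$ that visit a vertex of degree greater than $D$ is negligible. To see this, choose first a vertex of largest degree on the walk and its position, and apply \eqref{e:high} with $(1+\lambda)^D=de^{\sqrt x}$.

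For vertices $a,b$ and for $u\in I$, put
\[
 c(a,b)=|N(a)\cap N(b)\cap U|,\qquad q(a,u)=|N(a)\cap P_u|.
\]

\begin{lemma}\label{l:pairs}
Let $x^{-2/3}\leq\kappa\leq1$. The expected number of ordered pairs of distinct vertices $v,u\in U$ with $c(v,u)\geq\kappa D$ is $O(m/(\lambda\kappa))$.
\end{lemma}

\begin{proof}
The vertices of such a pair are non-adjacent. By \eqref{e:switch}, it is enough to show that the expected number of pairs $(v,u)\in U\times I$ with $q(v,u)\geq\kappa D$ is $O(m/\kappa)$. Let $k=\lceil3/\kappa\rceil$, and call $v\in U$ exceptional if it lies in at least $k$ of these pairs. The other vertices contribute at most $3m/\kappa$.

If $v$ is exceptional, remove $k$ of the corresponding vertices $u$ from $I$. In the new graph $G[U]$, the vertex $v$ has degree at least $3D$, and the removed vertices lie at distance two from $v$. Let $a$ be a vertex of largest degree in the closed neighbourhood of $v$ in that graph. Then $Y_a\geq3D$, at most $Y_a^2$ vertices lie at distance two from $v$, and a given $a$ arises from at most $Y_a+1\leq Y_a^2$ vertices $v$. By \eqref{e:switch} and \eqref{e:high}, the expected number of exceptional vertices is at most
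\[
 \E\sum_{a\in U,\ Y_a\geq 3D}Y_a^{2k+2}\leq n(3D)^{2k+2}d^{-3}\leq nd^{-3+o(1)},
\]
as $k=O(x^{2/3})$. Each lies in at most $d$ pairs, so together they contribute $o(m)$.
\end{proof}

\section{A census of singles}
Put $\eta=x^{-\delta}$ and $\theta=x^{-2/3}$. Distinct vertices $a,b$ are \emph{partners} if $c(a,b)>\eta D$, and a set is \emph{light} if it contains no two partners. Adjacent vertices are never partners. A block $P_u$ is \emph{heavy for $a$} if $q(a,u)\geq\theta D$. The block containing $a$ is never heavy for $a$.

We call a single $a\in P_u$ \emph{good} if it satisfies the following conditions.
\begin{enumerate}
 \item[(G1)] $|P_u|\leq D$ and $|N(a)\cap U|\leq D$.
 \item[(G2)] At most $D^2$ neighbours of $a$ are singles.
 \item[(G3)] At most $x^\delta/\theta$ blocks are heavy for $a$.
 \item[(G4)] At most $x^{2\delta}D$ singles outside $P_u$ are partners of $a$.
 \item[(G5)] At most $x^{4\delta}$ vertices $b\in P_u\setminus\{a\}$ have $c(a,b)>\eta^2D/2$.
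\end{enumerate}
A \emph{candidate} is a light set of two good singles in the same block.

\begin{lemma}\label{l:census}
The expected number of ordered pairs of adjacent singles is at most $(1+o(1))\lambda^2mD^3$. The expected number of candidates lies between $\frac12\lambda mD_0^2-o(\lambda mD^2)$ and $\frac12\lambda mD^2$.
\end{lemma}

\begin{proof}
We first show that the expected number of singles that are not good is $o(\lambda mD)$. In each count below we remove from $I$ the one or two vertices whose blocks are involved, and apply \eqref{e:switch}. This puts the whole configuration inside $U$ and can only increase the numbers $c(\cdot,\cdot)$. Each resulting configuration lies on a walk of length at most $4$ in $G[U]$. So, up to a negligible error, we may assume that its vertices have degree at most $D$ there.

A failure of (G1) gives an edge $ua$ with an end of degree greater than $D$, so these failures are negligible.

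Adjacent singles $a\in P_u$, $a'\in P_{u'}$ have $u\neq u'$ and give a path $uaa'u'$. Their expected number is at most $(1+o(1))\lambda^2mD^3$, as claimed in the lemma.

For the other three conditions, first choose a pair using Lemma \ref{l:pairs}, and then choose the remaining vertices as neighbours. This gives the following bounds on expected numbers.
\begin{itemize}
 \item Pairs $(a,u')$ with $a$ a single and $P_{u'}$ heavy for $a$: $O(\lambda^2D\cdot m/(\lambda\theta))$.
 \item Pairs of singles in different blocks that are partners: $O(\lambda^2D^2\cdot m/(\lambda\eta))$.
 \item Pairs in the same block with $c(a,b)>\eta^2D/2$: $O(\lambda D\cdot m/(\lambda\eta^2))$.
\end{itemize}
Dividing the four expectations by the thresholds in (G2)--(G5) gives $O(x^{-\delta}\lambda mD)$ in each case, which proves our first assertion.

By \eqref{e:switch} and Jensen's inequality, the expected number of ordered pairs of distinct singles in a common block is
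\[
 \lambda\,\E\sum_{u\in U}Y_u(Y_u-1)\geq\lambda mD_0(D_0-1).
\]
Those in blocks of size greater than $D$ are negligible. Among the rest, $o(\lambda mD^2)$ in expectation contain a single that is not good, and by (G5) at most $x^{4\delta}\lambda mD$ consist of two good partners. This gives the lower bound on candidates. The upper bound follows from (G1), since the expected number of singles is at most $\lambda mD$.
\end{proof}

\begin{lemma}\label{l:block}
A good single $a$ has at most $3x^{6\delta}$ good partners in any one block.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_r$ be such partners, and put $S_i=N(a)\cap N(b_i)\cap U$. These sets have size greater than $\eta D$ and lie in a set of size at most $D$. By Cauchy--Schwarz and (G5),
\[
 r^2\eta^2D\leq\sum_{i,j}|S_i\cap S_j|\leq \tfrac12r^2\eta^2D+r(x^{4\delta}+1)D.
\]
Hence $r\leq2(x^{4\delta}+1)/\eta^2\leq 3x^{6\delta}$.
\end{proof}

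Finally, let $A$ be the set of $v\in U$ that have $Y_v\leq D$ and at most $x^{3\delta}$ partners in $U$. By \eqref{e:high} and Lemma \ref{l:pairs},
\begin{equation}\label{e:A}
 \E|A|=(1-o(1))m.
\end{equation}

\section{Extending $I$ by a greedy process}
In this section $I$ is fixed, and all estimates are uniform in $I$. Define $t,w,p,\sigma,\mu$ by
\[
 e^t=Dx^{-7\delta},\quad w=\frac tD,\quad p=x^{-8\delta},\quad \sigma=pe^{-t-1}=\frac{x^{-\delta}}{eD},\quad \mu=x^{-7/10}.
\]
Thus $t=(1-6\delta)\log x+o(1)$.

\begin{lemma}\label{l:process}
There are a random independent set $J\subseteq A$, a random collection of \emph{open} blocks, and a random set $K$ of good singles in open blocks, with the following properties.
\begin{enumerate}
 \item No edge joins $J$ to $K$, and $\PP(v\in J)\geq(1-o(1))w$ for $v\in A$.
 \item Each candidate lies in $K$ with probability at least $(1-o(1))\mu\sigma^2$.
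 \item If $X$ is a set of at most six good singles that meets $r$ blocks, and $X_0\subseteq X$ is light, then
 \[
  \PP(X\subseteq K)\leq(1+o(1))\,\mu^r\sigma^{|X_0|}p^{|X\setminus X_0|}.
 \]
 \item Each block is open with probability $\mu$, independently of the part of $K$ that lies outside it.
\end{enumerate}
\end{lemma}

\subsection{The process}
For any vertex $v$ write $T_v=N(v)\cap A$. Put $\varepsilon=\eta^{1/4}$, and give each set $T\subseteq A$ the threshold
\[
 s(T)=(1+\varepsilon)w|T|+\eta.
\]
Each $v\in A$ carries a weight $W_v$, initially $w$, and we write $W(T)=\sum_{v\in T}W_v$. During the time interval $[0,1]$ the weights evolve by three rules.
\begin{itemize}
 \item Each $v\in A$ \emph{rings} at rate $W_v$. When it does, the weights of its neighbours are set to $0$.
 \item Between rings, the weights grow according to $W_v'=W_v\,W(T_v)$.
 \item As soon as $W(T_v\cap T_{v'})$ reaches $s(T_v\cap T_{v'})$ for some $v'\in A$, possibly $v'=v$, we \emph{discard} $v$ by setting $W_v=0$.
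\end{itemize}
Let $J$ be the set of vertices that ring at least once. A zero weight stays zero, so $J$ is independent.

Weights only increase continuously. So while $W_v>0$ we have $W(T_v)\leq(1+\varepsilon)t+\eta\leq t+1$. Consequently every weight is at most
\[
 \omega=we^{t+1}=e\,t\,x^{-7\delta},
\]
and almost surely there are finitely many events. The growth rule exactly compensates for the rings, so each $W_v$ is a martingale minus the weight lost by discarding $v$.

\subsection{Concentration}
We claim that for every $T\subseteq A$,
\begin{equation}\label{e:conc}
 \PP\bigl(W(T)\text{ ever reaches }s(T)\bigr)\leq\xi:=\exp(-x^{\delta/3}).
\end{equation}
We have $W(T)-w|T|\leq M_T$, where $M_T$ is a martingale that starts at $0$ and has only downward jumps. Its predictable quadratic variation $\langle M_T\rangle$ grows at rate
\[
 \sum_{z\in A}W_z\,W(T_z\cap T)^2=\sum_{v,v'\in T}W_vW_{v'}\,W(T_v\cap T_{v'}).
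\]
Consider a term with $W_v>0$. If $v'\neq v$ is not a partner of $v$, the discarding rule gives $W(T_v\cap T_{v'})\leq3\eta t$. The remaining $v'$ have total weight at most $(x^{3\delta}+1)\omega$, and for them $W(T_v\cap T_{v'})\leq t+1$. Note that $(x^{3\delta}+1)\omega(t+1)\leq\eta^2$. Write $s=s(T)\geq\eta$. Until $W(T)$ reaches $s$, the rate is therefore at most
\[
 3\eta ts^2+\eta^2s\leq4\eta ts^2.
\]

Since $e^{-y}-1+y\leq y^2/2$ for $y\geq0$, the process $\exp(\beta M_T-\beta^2\langle M_T\rangle/2)$ is a supermartingale for every $\beta>0$. If $W(T)$ reaches $s$, then at the first such time $M_T\geq s-w|T|\geq\varepsilon s/2$ and $\langle M_T\rangle\leq 4\eta ts^2$. Optional stopping with the best $\beta$ bounds the probability of this by
\[
 \exp\Bigl(-\frac{(\varepsilon s/2)^2}{8\eta ts^2}\Bigr)=\exp\Bigl(-\frac{x^{\delta/2}}{32t}\Bigr)\leq\xi.
\]
This proves \eqref{e:conc}. Note that $\xi$ is smaller than any fixed negative power of $x$.

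\subsection{The set $K$}
Let $\Lambda(T)$ be the integral of $W(T)$ over $[0,1]$. After running the process, declare each block open with probability $\mu$, independently. Then, for each good single $a$ that lies in an open block and has $J\cap T_a=\emptyset$, put $a$ into $K$ independently with probability
\[
 p\,\min\bigl(1,e^{\Lambda(T_a)-t-1}\bigr).
\]

\begin{proof}[Proof of Lemma \ref{l:process}]
Property (4) and the first part of (1) hold by construction.

For $v\in A$, at most $D^2$ vertices $v'\in A$ have $T_v\cap T_{v'}\neq\emptyset$. By \eqref{e:conc}, $v$ is discarded with probability at most $D^2\xi$, so $\E W_v\geq w-\omega D^2\xi=(1-o(1))w$ at all times. The expected number of rings of $v$ is therefore at least $(1-o(1))w$. After the first ring, the expected number of further rings is at most $\omega=o(1)$. This proves (1).

For $T\subseteq A$, the process
\[
 Z_T(\tau)=\mathbf 1[\text{no vertex of $T$ has rung by time }\tau]\,\exp\Bigl(\int_0^\tau W(T)\Bigr)
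\]
is a bounded martingale with mean $1$.

For (2), let $\{a,b\}$ be a candidate and put $T=T_a\cup T_b$. By (G1), $s(T_a)$ and $s(T_b)$ are at most $t+1$. Let $\mathcal E$ be the event that neither $W(T_a)$ nor $W(T_b)$ reaches its threshold. If we stop $Z_T$ when one of them does, it stays at most $e^{2t+2}$. Hence $\E[Z_T(1)\mathbf 1_{\mathcal E}]\geq1-2\xi e^{2t+2}=1-o(1)$. On $\mathcal E$ we have $\Lambda(T_a),\Lambda(T_b)\leq t+1$, and always $\Lambda(T_a)+\Lambda(T_b)\geq\Lambda(T)$. So, given the process, the probability that $\{a,b\}\subseteq K$ is at least $\mu\sigma^2Z_T(1)\mathbf 1_{\mathcal E}$. This proves (2).

For (3), put $T=\bigcup_{a\in X_0}T_a$. Since $X_0$ is light, \eqref{e:conc} shows that with probability at least $1-15\xi$ we have $\Lambda(T_a\cap T_b)\leq3\eta t$ for all distinct $a,b\in X_0$. In that case $\sum_{a\in X_0}\Lambda(T_a)\leq\Lambda(T)+45\eta t=\Lambda(T)+o(1)$. Therefore
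\[
 \PP(X\subseteq K)\leq\mu^rp^{|X|}\Bigl((1+o(1))e^{-(t+1)|X_0|}\,\E Z_T(1)+15\xi\Bigr),
\]
which gives (3).
\end{proof}

\section{Exchanging one vertex for two}
We now prove Proposition \ref{p:max}. Expectations are over both $I$ and the process.

\subsection{The case $D_0\leq0.95D$}
Here no exchanges are needed. By \eqref{e:shearer} and \eqref{e:sizes},
\[
 \E\,\alpha(G[U])\geq mf(0.95D)\geq\Bigl(\frac{20}{19}(1+\delta)-o(1)\Bigr)\frac nd\log x.
\]
Since $\alpha(G)\geq|I|+\alpha(G[U])$ and $1/19>0.052$, the proposition follows from \eqref{e:sizes}. From now on we assume that $D_0>0.95D$.

\subsection{The conflict graph}
An \emph{exchange} is a candidate contained in $K$. Two exchanges in different blocks \emph{conflict} if some edge of $G$ joins them. Put
\[
 \nu=\mu\sigma^2\lambda mD^2,\qquad M=\mu\sigma^2\lambda D^3=x^{3/10-2\delta+o(1)},
\]
so that $\nu/M=m/D$. By Lemmas \ref{l:census} and \ref{l:process}(2), the expected number of exchanges is at least $(\frac12\cdot0.95^2-o(1))\nu$. We delete exchanges in four steps, and show that each step deletes $o(\nu)$ in expectation. Recall that in expectation there are at most $\frac12\lambda mD^2$ candidates and at most $\lambda mD$ singles. It thus suffices to bound the loss by $o(\mu\sigma^2)$ per candidate, or by $o(\mu\sigma^2D)$ per good single.

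\smallskip
\emph{Step 1: Delete every exchange whose block contains a third vertex of $K$.}
Fix a candidate $\{a,b\}$. Its block has at most $D$ vertices, and by (G5) at most $2x^{4\delta}$ of them are partners of $a$ or $b$. By Lemma \ref{l:process}(3), the loss per candidate is
\[
 O\bigl(\mu\sigma^2(D\sigma+x^{4\delta}p)\bigr)=o(\mu\sigma^2).
\]

\smallskip
\emph{Step 2: Delete every exchange $\{a,b\}$ for which some open block is heavy for $a$ or $b$.}
By (G3) and Lemma \ref{l:process}(3),(4), the loss per candidate is
\[
 O(\mu\sigma^2\cdot\mu x^\delta/\theta)=O(\mu\sigma^2x^{\delta-1/30})=o(\mu\sigma^2).
\]
From now on we need only count configurations of exchanges in which no block involved is heavy for any vertex involved.

\smallskip
\emph{Step 3: Delete both members of every remaining conflicting pair whose union is not light.}
Write the pair as $\{a,b\},\{a',b'\}$ with $a$ adjacent to $a'$. The only possible pairs of partners are $(a,b')$, $(b,a')$ and $(b,b')$. After interchanging the two exchanges if necessary, either $(a,b')$ is a pair of partners, or $(b,b')$ is the only one. Fix the good single $a$.

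In the first case there are at most $x^{2\delta}D$ choices for $b'$ by (G4), and then at most $\theta D$ choices for $a'$. By Lemma \ref{l:block}, at most $3x^{6\delta}$ choices of $b$ are partners of $a'$. For these we apply Lemma \ref{l:process}(3) with $X_0=\{a,a'\}$. For the at most $D$ other choices we use $X_0=\{a,b,a'\}$.

In the second case there are at most $D$ choices for $b$, then $x^{2\delta}D$ for $b'$, and then $\theta D$ for $a'$. We use $X_0=\{a,b,a'\}$.

In total, the loss per good single is
\[
 O\bigl(\mu^2\sigma^2\cdot x^{2\delta}\theta D^2(x^{6\delta}+D\sigma)\bigr)=O\bigl(\mu\sigma^2D\cdot x^{9\delta-11/30}\bigr)=o(\mu\sigma^2D).
\]

\smallskip
Before the last step we count the remaining conflicts. An ordered conflicting pair gives a quadruple $(a,b,a',b')$ as above, which is now a light set. By Lemma \ref{l:census} and (G1), the expected number of such quadruples of good singles is at most $(1+o(1))\lambda^2mD^5$. Each lies in $K$ with probability at most $(1+o(1))\mu^2\sigma^4$. So the expected degree sum of the conflict graph is at most
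\begin{equation}\label{e:degsum}
 (1+o(1))\lambda^2mD^5\mu^2\sigma^4=(1+o(1))\nu M.
\end{equation}

\emph{Step 4: Delete one exchange from every triangle of the conflict graph.}
By Steps 1 and 3, the six vertices of such a triangle form a light set meeting three blocks. Choose an edge of $G$ for each of the three conflicts. These edges do not form a triangle of $G$, so they use both vertices of some exchange $\{a'',b''\}$. Thus $a''$ is adjacent to a vertex of a second exchange, and $b''$ is adjacent to a vertex of the third.

Fix the quadruple describing the second and third exchanges. There are $O(D^2)$ choices for $a''$ by (G2), and then $O(\theta D)$ choices for $b''$ by Step 2. By Lemma \ref{l:process}(3), the expected number of triangles is
\[
 O\bigl(\lambda^2mD^5\cdot\theta D^3\cdot\mu^3\sigma^6\bigr)=O(\nu M^2\theta/\lambda)=O(\nu x^{3/5-2/3})=o(\nu).
\]

\subsection{Completing the proof}
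Let $\cC$ be the conflict graph on the exchanges that are left. It is triangle-free, its expected order is at least $(\frac12\cdot0.95^2-o(1))\nu$, and its expected degree sum is bounded by \eqref{e:degsum}. By \eqref{e:shearer} and \eqref{e:sizes},
\[
 \E\,\alpha(\cC)\geq\Bigl(\frac{0.95^4}4-o(1)\Bigr)\frac\nu M\log M\geq(0.061-\delta)\frac nd\log x.
\]
By \eqref{e:A} and Lemma \ref{l:process}(1),
\[
 \E|J|\geq(1-o(1))mw\geq(1-6\delta-o(1))\frac nd\log x.
\]

Take a largest independent set of $\cC$. By Step 1, its exchanges lie in distinct blocks. Start from $I\cup J$ and, for each of these exchanges $\{a,b\}\subseteq P_u$, replace $u$ by $a$ and $b$. The result is independent in $G$. Indeed, $a$ and $b$ are not adjacent to each other, their only neighbour in $I$ is $u$, they have no neighbour in $J$, and the chosen exchanges do not conflict. Hence
\[
 \alpha(G)\geq\E\bigl(|I|+|J|+\alpha(\cC)\bigr)\geq\frac nd\bigl(x+(0.061-8\delta-o(1))\log x\bigr).
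\]
Since $0.061-8\delta=0.053$, this proves Proposition \ref{p:max}, and with it Theorem \ref{t:main}.\qed

\section{What remains open}
The two statements one would most like to have are $R(3,10)=40$ and $R(3,k)=(\frac12+o(1))k^2/\log k$, and we prove neither. The estimates behind Theorem \ref{t:main} need $k$ to be very large, so they say nothing about $k=10$. They also leave the leading constant unchanged.

We have not optimised the constant $\frac1{20}$. The proof uses only exchanges of one vertex for two, and it would be interesting to know how much more can be gained from longer augmenting paths.

\end{document}
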